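\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ds}{\widetilde{d\sigma}}

\title[The Sharp Lacunary Exponent]{The Sharp Exponent for Lacunary Discrete Spherical Maximal Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_\lambda$ be the average over the lattice points on the sphere of radius $\lambda$ in $\Z^d$, $d\geq5$. We show that
\[
\bigl\lVert \sup_k \lvert A_{\lambda_k}f\rvert \bigr\rVert_{\ell^p(\Z^d)}\lesssim \lVert f\rVert_{\ell^p(\Z^d)}
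\]
holds for every lacunary sequence of radii if and only if $p>\frac{d-1}{d-2}$. At the critical index the restricted weak type inequality is always true, and the weak type inequality can fail. The same holds for $d=4$ when $4\nmid\lambda_k^2$. This answers a question of Kesler, Lacey and Mena, and disproves the conjecture that the critical index is $\frac d{d-1}$. The upper bounds need only polynomial growth of the radii.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine the exponents $p$ for which all lacunary discrete spherical maximal operators are bounded on $\ell^p$. For $\lambda^2\in\mathbb N$, put $\Sigma_\lambda=\{n\in\Z^d : |n|=\lambda\}$ and
\[
A_\lambda f(x)=\frac1{|\Sigma_\lambda|}\sum_{n\in\Sigma_\lambda}f(x-n).
\]
The dimension is always $d\geq4$. If $d\geq5$, every such radius is called \emph{admissible}; if $d=4$ we also require $4\nmid\lambda^2$. For admissible radii $|\Sigma_\lambda|\gtrsim\lambda^{d-2}$. Given a sequence $\Lambda=\{\lambda_k : k\geq1\}$ of radii, write
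\[
A_\Lambda f=\sup_k|A_{\lambda_k}f| .
\]
The sequence is \emph{lacunary} if $\lambda_{k+1}^2\geq2\lambda_k^2$ for all $k$.

When $\Lambda$ contains all radii and $d\geq5$, Magyar, Stein and Wainger \cite{MSW} proved that $A_\Lambda$ is bounded on $\ell^p$ exactly for $p>\frac d{d-2}$. Kesler, Lacey and Mena \cite{KLM} obtained the larger range $p>\frac{d-2}{d-3}$ for lacunary $\Lambda$ and $d\geq5$, and asked for the best index valid for all lacunary sequences. That index turns out to be
\[
p_\ast=\frac{d-1}{d-2}.
\]

\begin{theorem}\label{t:upper}
Let $d\geq4$ and let $\Lambda$ be a lacunary sequence of admissible radii. Then
\begin{equation}\label{e:RWT}
\lvert\{A_\Lambda\one_F>\alpha\}\rvert\lesssim\alpha^{-p_\ast}|F|,\qquad F\subset\Z^d,\ \alpha>0,
\end{equation}
and $A_\Lambda$ is bounded on $\ell^p(\Z^d)$ for all $p>p_\ast$. These conclusions hold, more generally, for any sequence of admissible radii with $\inf_k\lambda_k/k^{d+2}>0$.
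\end{theorem}

In dimension five the index drops from $3/2$ to $4/3$. In dimension four it drops from $5/3$ to $3/2$; the earlier value comes from the range $p>\frac{d+1}{d-1}$ of Anderson and Madrid \cite{AM}. Special sequences can do better, as shown by Hughes \cite{H1} and Cook \cite{C}. For factorial sequences see also \cite{KLM} and the endpoint results of Lee, Li, Liang and Shen \cite{LLLS}.

\bigskip

In the other direction, a construction of Zienkiewicz, developed by Cook and Hughes \cite{CH}, gives lacunary sequences for which $A_\Lambda$ is unbounded when $p<\frac d{d-1}$. Hughes \cite[Conjecture 1 and Remark 1]{H2} has conjectured a formula for the critical index of any set of radii, which would give boundedness for $p>\frac d{d-1}$ in the lacunary case. Our second result shows that this is false in every dimension $d\geq5$, and that Theorem~\ref{t:upper} is sharp.

\begin{theorem}\label{t:lower}
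Let $d\geq4$, and let $\Lambda$ be a sequence of admissible radii such that $\{\lambda_k^2\}$ meets every residue class to every odd squarefree modulus. Then $A_\Lambda$ does not map $\ell^{p_\ast,t}$ to $\ell^{p_\ast,\infty}$ for any $t>1$. In particular, it is not of weak type $(p,p)$ for any $1\leq p\leq p_\ast$.
\end{theorem}

A lacunary example is $\lambda_k^2=(k+2)!+2k+1$, and there are examples that grow as fast as one likes. The endpoint behavior thus differs from that of the full supremum, where Ionescu's restricted weak type bound \cite{I} has recently been strengthened to a weak type bound by Lai and Liu \cite{LL}.

\bigskip

The outer layer of the proof is the splitting argument of Bourgain \cite{B1}, as used in \cite{I,KLM}. Inside it, we sort the major arcs by the exact denominator of the \emph{frequency}, as in \cite{B2}, and not by the modulus of the circle method. Different denominators are then orthogonal. The dependence on the radius is removed one denominator at a time, by an $L^2$ estimate in the residue class. What is left is an inequality that does not mention spheres, and it can be proved with no loss of $\epsilon$. The lower bound tests on periodic functions, as do the examples in \cite{CH}. The new point is that small gains at distinct primes multiply.

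The arithmetic is isolated in \S\ref{s:per}. Theorem~\ref{t:upper} is proved in \S\ref{s:upper}, and Theorem~\ref{t:lower} in \S\ref{s:lower}.

\section{The Periodic Case}\label{s:per}

The index $p_\ast$ is already visible when very large spheres act on periodic functions, and we prove here the estimates that belong to that setting.

Let $e(x)=e^{2\pi ix}$. We write $\E$ for the mean of a periodic function on $\Z^d$, and $\PP$ for the density of a periodic set. Norms of periodic functions are taken with respect to $\E$. The letter $v$ denotes a prime, $m$ denotes the square of an admissible radius, and $[q_1,\dots,q_s]$ is a least common multiple. The \emph{denominator} of $\theta\in\Q^d$ is the least $q\geq 1$ with $q\theta\in\Z^d$, and $\Theta_q$ is the set of points of $[0,1)^d$ with denominator $q$.

For $a\in\Z_r^\times$ and $\theta\in\Q^d$, set
\[
G(a/r,\theta)=\E_n\,e\bigl(a|n|^2/r-\theta\cdot n\bigr),\qquad
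K_m(r,\theta)=\sum_{a\in\Z_r^\times}e(-am/r)\,G(a/r,\theta).
\]
Both vanish unless $r\theta\in\Z^d$. The Gauss sums satisfy $|G(a/r,\theta)|\leq(2/r)^{d/2}$, and the $2$ can be replaced by $1$ when $r$ is odd. By the Chinese remainder theorem,
\begin{equation}\label{e:mult}
K_m(r_1r_2,\theta_1+\theta_2)=K_m(r_1,\theta_1)K_m(r_2,\theta_2)
\end{equation}
if $\gcd(r_1,r_2)=1$ and $r_i\theta_i\in\Z^d$. Orthogonality of characters gives
\begin{equation}\label{e:count}
\sum_{i=0}^IK_m(v^i,\theta)=v^I\,\E_n\,\one_{\{|n|^2\equiv m\bmod v^I\}}\,e(-\theta\cdot n).
\end{equation}
Also, with $\varphi$ denoting Euler's function, the assumption $d\geq4$ gives
\begin{equation}\label{e:geom}
\sum_{i\geq j}\varphi(v^i)v^{-id/2}=v^{j(1-d/2)}\frac{1-v^{-1}}{1-v^{1-d/2}}\leq v^{j(1-d/2)},\qquad j\geq1 .
\end{equation}

The local densities $\beta_v(m)=\sum_{i\geq0}K_m(v^i,0)$ obey
\begin{equation}\label{e:beta}
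\beta_2(m)\geq8^{1-d},\qquad 1-v^{-3/2}\leq\beta_v(m)\leq1+v^{-3/2}+v^{-1}\one_{v\mid m}\quad(v\text{ odd}).
\end{equation}
Indeed, for odd $v$ we have $|\beta_v(m)-1|\leq v^{1-d/2}$ by \eqref{e:geom}, which is enough if $d\geq5$. If $d=4$, then $G(a/v^i,0)=v^{-2i}$, and evaluating the Ramanujan sums gives $\beta_v(m)=(1+v^{-1})(1-v^{-j-1})$, where $v^j\,\|\,m$. For $v=2$, admissibility implies that $m-1$ is a sum of $d-1$ squares modulo $8$. Every integer congruent to $1$ modulo $8$ is a square modulo $2^I$, so the bound follows from \eqref{e:count}.

For $\theta$ with denominator $q$, define
\begin{equation}\label{e:gamma}
\gamma_m(\theta)=\prod_{v\mid q}\beta_v(m)^{-1}\sum_{r\in\mathcal D_q}K_m(r,\theta),
\end{equation}
where $\mathcal D_q$ is the set of multiples of $q$ that have the same prime factors as $q$. Thus $\gamma_m(0)=1$. Lemma~\ref{l:near} below shows that $\gamma_{\lambda^2}(\theta)$ approximates the multiplier of $A_\lambda$ at $\theta$ when $\lambda$ is large. For a single denominator, the supremum over $m$ is easily controlled.

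\begin{lemma}\label{l:one}
For all $q\geq 1$ and all complex numbers $c_\theta$,
\[
\Bigl[\E_z\sup_m\Bigl|\sum_{\theta\in\Theta_q}\gamma_m(\theta)c_\theta\,e(\theta\cdot z)\Bigr|^2\Bigr]^{1/2}
\lesssim q^{1-d/2}\Bigl[\sum_{\theta\in\Theta_q}|c_\theta|^2\Bigr]^{1/2}.
\]
In particular, $|\gamma_m(\theta)|\lesssim q^{1-d/2}$ for $\theta\in\Theta_q$.
\end{lemma}

\begin{proof}
The product in \eqref{e:gamma} is bounded uniformly in $q$ and $m$, by \eqref{e:beta}. Otherwise $m$ enters only through the phases $e(-am/r)$, which do not depend on $\theta$. So the supremum is at most a constant times
\[
\sum_{r\in\mathcal D_q}\sum_{a\in\Z_r^\times}\Bigl|\sum_{\theta\in\Theta_q}G(a/r,\theta)c_\theta\,e(\theta\cdot z)\Bigr|.
\]
Apply Parseval's identity and the Gauss sum bound to each term. By \eqref{e:geom}, we have $\sum_{r\in\mathcal D_q}\varphi(r)r^{-d/2}\leq q^{1-d/2}$.
\end{proof}

The next two lemmas govern the interaction of different denominators. The vanishing used in the first is familiar from Ionescu and Wainger \cite{IW}. Expanding a high moment in terms of least common multiples is also the way a lemma of Bourgain on Ramanujan sums is proved in \cite[\S3]{KLM}.

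\begin{lemma}\label{l:product}
Let $s\geq2$. For $1\leq i\leq s$, let $H_i$ be a linear combination of the characters $e(\theta\cdot z)$, $\theta\in\Theta_{q_i}$. Then
\[
\Bigl|\E\prod_{i=1}^sH_i\Bigr|\leq\frac{(q_1\cdots q_s)^{d/2}}{[q_1,\dots,q_s]^d}\prod_{i=1}^s\|H_i\|_2 .
\]
\end{lemma}

\begin{proof}
The left side is zero unless $\theta_1+\dots+\theta_s\in\Z^d$ for some $\theta_i\in\Theta_{q_i}$. So we may assume that each $q_i$ divides the least common multiple of the others. Fix a prime $v$, and let $v^{j_i}\,\|\,q_i$. Then $J=\max_ij_i$ is attained at least twice, say at $i=1,2$. If $h_i\geq0$ depends only on $z$ modulo $v^{j_i}$, then $\|h_i\|_\infty\leq v^{j_id/2}\|h_i\|_2$. Hence
\[
\E\prod_{i=1}^s h_i\leq\|h_1\|_2\|h_2\|_2\prod_{i\geq3}\|h_i\|_\infty\leq v^{(j_1+\dots+j_s)d/2-Jd}\prod_{i=1}^s\|h_i\|_2 .
\]
The residues of $z$ modulo powers of distinct primes are independent variables. Apply the last inequality in one of these variables at a time, each time replacing $|H_i|$ by its $L^2$ norm in that variable. The constants multiply to the one claimed.
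\end{proof}

\begin{lemma}\label{l:lcm}
For integers $s\geq d$ and $Q\geq1$,
\[
\sum_{q_1,\dots,q_s\leq Q}\frac{q_1\cdots q_s}{[q_1,\dots,q_s]^d}\lesssim_s Q^{s-d+1}.
\]
\end{lemma}

\begin{proof}
Change variables to $n=[q_1,\dots,q_s]$ and $b_i=n/q_i$. The summand is $n^{s-d}/(b_1\cdots b_s)$. The integer $n$ is a multiple of $b=[b_1,\dots,b_s]$, and $n\leq Q\min_ib_i$. For fixed $b_1,\dots,b_s$, the sum over $n$ is therefore at most
\[
\frac{(Q\min_ib_i)^{s-d+1}}{b\cdot b_1\cdots b_s}\leq\frac{Q^{s-d+1}}{b\max_ib_i}\leq\frac{Q^{s-d+1}}{b^{1+1/s}} .
\]
Each $b$ arises from at most $\tau(b)^s$ tuples, where $\tau$ is the divisor function. The series $\sum_b\tau(b)^sb^{-1-1/s}$ converges.
\end{proof}

Here is how the lemmas fit together. Write a periodic function as $\phi=\sum_q\phi_q$, where $\phi_q$ has frequencies in $\Theta_q$. By Lemma~\ref{l:one}, the denominators of size $Q$ contribute at most a constant times $\sum_{Q/2<q\leq Q}q^{1-d/2}\|\phi_q\|_2$ to the norm of the maximal function. This is $O(Q^{1-(d-1)/p'}\|\phi\|_p)$ for $p=2$ by orthogonality, and for even integers $p'\geq d$ by duality and the last two lemmas. The power of $Q$ changes sign at $p=p_\ast$. In \S\ref{s:upper} this argument is carried out in full on $\Z^d$.

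Three comments on the hypotheses and the method are in order.
\begin{enumerate}
\item Some restriction is needed when $d=4$. For $\lambda_k=2^k$, each sphere has $24$ points, so $A_\Lambda\one_{\{0\}}$ lies in no $\ell^p$ with $p<\infty$.
\item For $d\geq5$ and strictly increasing radii, taking $F=\{0\}$ in \eqref{e:RWT} shows that $\lambda_k\gtrsim k$ is necessary. We do not know whether it is sufficient, and we do not expect the power $d+2$ in Theorem~\ref{t:upper} to be optimal.
\item The lemmas above use no cancellation in Kloosterman sums. Such cancellation enters only in approximating the multiplier of $A_\lambda$.
\end{enumerate}

\section{Sequences of Polynomial Growth}\label{s:upper}

Theorem~\ref{t:upper} rests on the following decomposition. Put $p_1=1$ and $p_3=2$, and define $p_2$ by $p_2'=d-\frac12$, so that $\frac d{d-1}<p_2<p_\ast$.

\begin{lemma}\label{l:key}
Let the radii $\lambda_k\geq k^{d+2}$ be admissible, and let $f=\one_F$ with $F$ finite. For each real $N\geq1$ we have $A_\Lambda f\leq M_1+M_2+M_3$, where
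\begin{equation}\label{e:Ms}
\|M_i\|_{p_i}^{p_i}\lesssim N^{d-1-(d-2)p_i}|F|,\qquad i=1,2,3 .
\end{equation}
\end{lemma}

To deduce the Theorem, suppose that $\lambda_k\geq ck^{d+2}$. This holds for lacunary sequences, with $c$ depending only on $d$. Choose an integer $D$ with $cD^{d+2}\geq1$. Apart from fewer than $D$ terms, $\Lambda$ is the union of the sequences $\{\lambda_{Dk+j}:k\geq1\}$, $0\leq j<D$. So we may take $c=1$. For $0<\alpha<1$, use the Lemma with $N=\alpha^{-1/(d-2)}$. Chebyshev's inequality gives
\[
|\{A_\Lambda f>\alpha\}|\lesssim\sum_{i=1}^3\alpha^{-p_i}N^{d-1-(d-2)p_i}|F|=3\alpha^{-p_\ast}|F| .
\]
For $\alpha\geq1$ the set is empty. This is \eqref{e:RWT}, and interpolation with the trivial $\ell^\infty$ bound gives the strong type inequalities.

\smallskip

We now set up the proof of the Lemma. Write $\widehat f(\xi)=\sum_nf(n)e(-n\cdot\xi)$, and use a tilde for the Fourier transform on $\R^d$. Let $a_\lambda$ be the multiplier of $A_\lambda$. Let $d\sigma_\lambda$ be the uniform probability measure on the sphere of radius $\lambda$ in $\R^d$, and $d\sigma=d\sigma_1$. Then
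\begin{equation}\label{e:decay}
|\ds(\xi)|\lesssim(1+|\xi|)^{-\frac{d-1}2}.
\end{equation}
Fix a radial Schwartz function $\psi$ with $\one_{|\xi|\leq1/2}\leq\widetilde\psi(\xi)\leq\one_{|\xi|\leq1}$, and put $\psi_L(x)=L^{-d}\psi(x/L)$.

From here on, $s$ is the even member of $\{d,d+1\}$, and $Q$ runs over $1,2,4,\dots$. We write $q\sim Q$ for $Q/2<q\leq Q$, and set
\[
L=L_Q=2sQ^s .
\]
For $q\sim Q$, let $B_\lambda^q$ be the operator with multiplier
\[
b_\lambda^q(\xi)=\sum_{\theta\in\Theta_q+\Z^d}\gamma_{\lambda^2}(\theta)\,\widetilde\psi\bigl(L(\xi-\theta)\bigr)\,\ds\bigl(\lambda(\xi-\theta)\bigr).
\]
Distinct points with denominators at most $Q$ are at least $Q^{-2}>2/L$ apart. So all the cutoffs belonging to one value of $Q$ have disjoint supports. Define
\[
B_Q^\ast f=\sum_{q\sim Q}\sup_\lambda|B^q_\lambda f|,\qquad E_k=A_{\lambda_k}-\sum_{Q\leq k}\sum_{q\sim Q}B^q_{\lambda_k},
\]
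where the supremum is over \emph{all} admissible radii. The two estimates we need are these.

\begin{proposition}\label{p:B}
For $\frac d{d-1}<p\leq2$, we have $\|B_Q^\ast f\|_p\lesssim Q^{1-\frac{d-1}{p'}}\|f\|_p$.
\end{proposition}

\begin{proposition}\label{p:E}
If $\lambda_k\geq k^{d+2}$, then $\|E_kf\|_2\lesssim k^{1-d/2}\|f\|_2$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{l:key}]
Take
\[
M_1=\sum_{k\leq N}A_{\lambda_k}f,\qquad M_2=\sum_{Q\leq N}B_Q^\ast f,\qquad
M_3=\sum_{Q>N}B^\ast_Qf+\Bigl[\sum_{k>N}|E_kf|^2\Bigr]^{1/2}.
\]
Their sum dominates $A_\Lambda f$, and $\|M_1\|_1\leq N|F|$. The power of $Q$ in Proposition~\ref{p:B} is positive at $p=p_2$, so $\|M_2\|_{p_2}\lesssim N^{1-(d-1)/p_2'}|F|^{1/p_2}$. At $p=2$ that power is $\frac{3-d}2<0$. Since also $\sum_{k>N}k^{2-d}\lesssim N^{3-d}$, we get $\|M_3\|_2^2\lesssim N^{3-d}|F|$. These are the three cases of \eqref{e:Ms}.
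\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:B}]
Let $f$ be finitely supported. For $u\in\R^d$ and $q\sim Q$, put
\[
f_\theta(u)=\sum_{y\in\Z^d}f(y)e(-\theta\cdot y)\psi_L(u-y),\qquad
S_qf(u)=\Bigl[\sum_{\theta\in\Theta_q}|f_\theta(u)|^2\Bigr]^{1/2}.
\]
Note that $\widetilde{f_\theta}(\eta)=\widehat f(\theta+\eta)\widetilde\psi(L\eta)$. As $s'\leq\frac d{d-1}$, it is enough to prove
\begin{align}
\bigl\|\sup_\lambda|B^q_\lambda f|\bigr\|_{\ell^p}&\lesssim q^{1-d/2}\|S_qf\|_{L^p(\R^d)},&&\tfrac d{d-1}<p\leq2,\label{e:first}\\
\sum_{q\sim Q}q^{1-d/2}\|S_qf\|_{L^p(\R^d)}&\lesssim Q^{1-\frac{d-1}{p'}}\|f\|_{\ell^p},&&s'\leq p\leq2.\label{e:second}
\end{align}

\smallskip
\emph{Proof of \eqref{e:first}.} This is a sampling argument in the spirit of \cite[\S2]{MSW}. Treat the residue class and the position as separate variables, by setting
\[
\Phi_\lambda(z,u)=\sum_{\theta\in\Theta_q}\gamma_{\lambda^2}(\theta)e(\theta\cdot z)f_\theta(u),\qquad \Phi(z,u)=\sup_\lambda|\Phi_\lambda(z,u)| .
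\]
These are $q$-periodic in $z\in\Z^d$. Since $f_\theta=\psi_{L/2}\ast f_\theta$, we have
\[
B^q_\lambda f(x)=\bigl(d\sigma_\lambda\ast\Phi_\lambda(x,\cdot)\bigr)(x)=\int_{\R^d}\psi_{L/2}(x-u)\bigl(d\sigma_\lambda\ast\Phi_\lambda(x,\cdot)\bigr)(u)\,du .
\]
Let $\mathcal Ag=\sup_{t>0}d\sigma_t\ast|g|$. By Stein's theorem \cite{S}, $\mathcal A$ is bounded on $L^p(\R^d)$ for $p>\frac d{d-1}$. H\"older's inequality gives
\[
\sup_\lambda|B^q_\lambda f(x)|^p\lesssim\int_{\R^d}|\psi_{L/2}(x-u)|\,\bigl(\mathcal A[\Phi(x,\cdot)](u)\bigr)^p\,du .
\]
Because $L/2\geq q$, the sum of $|\psi_{L/2}(x-u)|$ over $x$ in one residue class modulo $q$ is $O(q^{-d})$, uniformly in $u$. Therefore
\[
\bigl\|\sup_\lambda|B^q_\lambda f|\bigr\|_{\ell^p}^p
\lesssim\E_z\bigl\|\mathcal A[\Phi(z,\cdot)]\bigr\|_{L^p}^p
\lesssim\int_{\R^d}\E_z\Phi(z,u)^p\,du .
\]
As $p\leq2$, Lemma~\ref{l:one} bounds the last integrand by a constant times $(q^{1-d/2}S_qf(u))^p$.

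\smallskip
\emph{Proof of \eqref{e:second}.} The inequality says that the linear map $f\mapsto(q^{1-d/2}f_\theta)_{q,\theta}$ is bounded from $\ell^p$ to the mixed norm space $\ell^1_q(L^p_u(\ell^2_\theta))$. The power of $Q$ is affine in $1/p$. By the Riesz--Thorin theorem for mixed norms \cite{BP}, only $p=2$ and $p=s'$ need to be considered.

For $p=2$, Plancherel's theorem and the disjointness of the cutoffs give $\sum_{q\sim Q}\|S_qf\|_2^2\leq\|f\|_2^2$. Cauchy--Schwarz in $q$ then yields the factor $Q^{(3-d)/2}$, as required.

For $p=s'$ we dualize. Let $g_\theta$ be Schwartz functions on $\R^d$ with
\[
\Bigl\|\Bigl[\sum_{\theta\in\Theta_q}|g_\theta|^2\Bigr]^{1/2}\Bigr\|_{L^s}\leq1\qquad\text{for each }q\sim Q,
\]
and put
\[
H_q(z,u)=\sum_{\theta\in\Theta_q}e(\theta\cdot z)\,(\psi_L\ast g_\theta)(u),\qquad H(y)=\sum_{q\sim Q}q^{1-d/2}H_q(y,y).
\]
Then $\sum_{q\sim Q}q^{1-d/2}\sum_{\theta\in\Theta_q}\langle f_\theta,g_\theta\rangle=\sum_yf(y)\overline{H(y)}$. So we must show that $\|H\|_{\ell^s}^s\lesssim Q^{s-d+1}$.

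Expand the even power, and let $H_{q_i}^\sharp$ stand for $H_{q_i}$ when $i$ is odd and for its conjugate when $i$ is even. We claim that
\begin{equation}\label{e:Poisson}
\sum_{y\in\Z^d}\prod_{i=1}^sH^\sharp_{q_i}(y,y)=\int_{\R^d}\E_z\prod_{i=1}^sH^\sharp_{q_i}(z,u)\,du .
\end{equation}
Indeed, $\prod_iH^\sharp_{q_i}(z,u)$ is a finite sum of terms $e(\theta\cdot z)P(u)$. Here $\theta$ has denominator at most $Q^s$, and $P$ is a Schwartz function with $\widetilde P$ supported in $|\eta|\leq s/L=\frac12Q^{-s}$. Either $\theta\in\Z^d$, or $\theta$ is at distance at least $Q^{-s}$ from $\Z^d$. By Poisson summation, $\sum_ye(\theta\cdot y)P(y)$ equals $\int P$ in the first case and $0$ in the second. This proves \eqref{e:Poisson}.

By Parseval's identity and Minkowski's inequality, the function $u\mapsto\|H_q(\cdot,u)\|_2$ has $L^s$ norm at most $\|\psi\|_1$. Apply Lemma~\ref{l:product} for each $u$ in \eqref{e:Poisson}, and then H\"older's inequality in $u$. This gives
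\[
\|H\|_{\ell^s}^s\lesssim\sum_{q_1,\dots,q_s\sim Q}(q_1\cdots q_s)^{1-d/2}\,\frac{(q_1\cdots q_s)^{d/2}}{[q_1,\dots,q_s]^d}\lesssim Q^{s-d+1},
\]
the last step being Lemma~\ref{l:lcm}.
\end{proof}

It remains to prove Proposition~\ref{p:E}. We use Magyar's Kloosterman refinement of the decomposition in \cite{MSW}; see \cite[Lemma 1 and (1.13)]{M}, and also \cite{AM}. For $d\geq4$, $m=\lambda^2$ and $\epsilon>0$, it states that, uniformly in $\xi$,
\begin{multline}\label{e:Magyar}
\frac{|\Sigma_\lambda|}{c_d\lambda^{d-2}}\,a_\lambda(\xi)=\sum_{r\leq\lambda}\sum_{\ell\in\Z^d}K_m(r,\ell/r)\,\Psi(r\xi-\ell)\,\ds\bigl(\lambda(\xi-\ell/r)\bigr)\\
+O\bigl(\lambda^{-\frac{d-3}2+\epsilon}\bigr).
\end{multline}
Here $c_d>0$ is a constant, and $\Psi$ is smooth, supported in $[-\frac14,\frac14]^d$, and equal to one on $[-\frac18,\frac18]^d$. Moreover, if $r=2^jr_1$ with $r_1$ odd, Weil's bound gives
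\[
\kappa(r):=\sup_\theta|K_m(r,\theta)|\lesssim r^{-\frac{d-1}2+\epsilon}\bigl(2^j\gcd(r_1,m)\bigr)^{1/2}.
\]
The sum of the last factor over $r\leq T$ is at most $\sum_{j\geq0}\sum_{g\mid m}T(2^jg)^{-1/2}\lesssim\tau(m)T$. Hence, for $T\geq1$,
\begin{equation}\label{e:kappa}
T^{-\frac{d-1}2}\sum_{r\leq T}r^{\frac{d-1}2}\kappa(r)+\sum_{r>T}\kappa(r)\lesssim(\lambda T)^\epsilon\,T^{-\frac{d-3}2}.
\end{equation}
From these facts we extract an approximation with a single term.

\begin{lemma}\label{l:near}
Let $\lambda$ be admissible and $\xi\in\R^d$. Among the rational points with denominator at most $T=\lambda^{1/2}$, let $\theta$ be one nearest to $\xi$. Then
\[
a_\lambda(\xi)=\gamma_{\lambda^2}(\theta)\,\ds\bigl(\lambda(\xi-\theta)\bigr)+O\bigl(\lambda^{-\frac{d-3}4+\epsilon}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{e:kappa}, we may drop the terms with $r>T$ from \eqref{e:Magyar}. If $r\leq T$ and $\ell/r\neq\theta$, then $|\ell/r-\theta|\geq1/(rT)$, and the choice of $\theta$ forces
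\begin{equation}\label{e:far}
\lambda|\xi-\ell/r|\geq\frac{\lambda}{2rT}=\frac T{2r}.
\end{equation}
At most one $\ell$ contributes for each $r$. So \eqref{e:decay} and \eqref{e:kappa} let us drop these terms too. In the terms with $\ell/r=\theta$ we may replace $\Psi$ by $1$ at the same cost, since $\Psi(r\xi-\ell)\neq1$ implies $\lambda|\xi-\theta|\geq\lambda/(8r)\geq T/(8r)$. Finally, use \eqref{e:kappa} to extend the sum to all $r\geq1$.

The resulting series converges absolutely. By \eqref{e:mult} and \eqref{e:gamma}, it is $\sum_rK_m(r,\theta)=\mathfrak S\gamma_m(\theta)$, where $\mathfrak S=\prod_v\beta_v(m)$. Thus
\[
\frac{|\Sigma_\lambda|}{c_d\lambda^{d-2}}\,a_\lambda(\xi)=\mathfrak S\,\gamma_m(\theta)\,\ds\bigl(\lambda(\xi-\theta)\bigr)+O\bigl(\lambda^{-\frac{d-3}4+\epsilon}\bigr).
\]
The case $\xi=0$ shows that $\mathfrak S$ equals $|\Sigma_\lambda|/(c_d\lambda^{d-2})$ up to the same error. This ratio is bounded below, and $\gamma_m$ is bounded, so we may divide by the ratio.
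\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:E}]
Let $\lambda=\lambda_k$, fix $\xi$, and take $T$ and $\theta$ as in Lemma~\ref{l:near}. Then $T\geq k$. The error in that Lemma is $O(k^{1-d/2})$, because $(d+2)(d-3)/4>(d-2)/2$ for $d\geq4$. By Plancherel's theorem, it suffices to show that
\[
\sum_{Q\leq k}\sum_{q\sim Q}b^q_\lambda(\xi)=\gamma_{\lambda^2}(\theta)\,\ds\bigl(\lambda(\xi-\theta)\bigr)+O(k^{1-d/2}).
\]
For each $Q$, at most one rational point contributes to the left side. By Lemma~\ref{l:one}, \eqref{e:decay} and \eqref{e:far}, the points other than $\theta$ contribute at most a constant times
\[
\sum_{Q\leq k}Q^{1-d/2}(Q/T)^{\frac{d-1}2}\lesssim k^{1/2}T^{-\frac{d-1}2}\leq k^{1-d/2}.
\]
If the denominator of $\theta$ is not among the $q$ on the left, then it exceeds $k/2$, and so $|\gamma_{\lambda^2}(\theta)|\lesssim k^{1-d/2}$. Otherwise, the term for $\theta$ on the left equals the main term on the right, unless $|\xi-\theta|\geq1/(2L_Q)\gtrsim k^{-d-1}$. In that event $\lambda|\xi-\theta|\gtrsim k$, and both terms are $O(k^{-(d-1)/2})$ by \eqref{e:decay}.
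\end{proof}

The proof of Theorem~\ref{t:upper} is complete.

\section{Sequences that Meet Every Residue Class}\label{s:lower}

Let $\Lambda$ be as in Theorem~\ref{t:lower}, and let $W$ be odd and squarefree. At the point $x$ we will select a radius with $\lambda_k^2\equiv|x|^2 \pmod W$, so that all the selected spheres pass through the origin modulo $W$. The Lemma below measures how much they pile up elsewhere. Write $\gcd(y,W)$ for the greatest common divisor of $W$ and the coordinates of $y$.

\begin{lemma}\label{l:gcd}
For every nonnegative $W$-periodic function $\phi$ on $\Z^d$,
\[
\E_x\,A_\Lambda\phi(x)\gtrsim\E_y\,\phi(y)\gcd(y,W),
\]
with a constant that depends only on $d$.
\end{lemma}

\begin{proof}
Put $w_m(z)=\sum_{q\mid W}\sum_{\theta\in\Theta_q}\gamma_m(\theta)e(\theta\cdot z)$. Lemma~\ref{l:near}, applied at the points $\xi\in W^{-1}\Z^d$, shows that for fixed $W$ and $\phi$,
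\begin{equation}\label{e:limit}
A_\lambda\phi(x)=\E_y\,w_{\lambda^2}(x-y)\phi(y)+o(1),\qquad\lambda\to\infty .
\end{equation}
By \eqref{e:mult}, \eqref{e:count} and \eqref{e:gamma}, we have $w_m=\prod_{v\mid W}w_{m,v}$, where
\[
w_{m,v}(z)=\beta_v(m)^{-1}\lim_{I\to\infty}v^I\,\PP\bigl(|n|^2\equiv m\bmod v^I\bigm| n\equiv z\bmod v\bigr)\geq0 .
\]
If $z\not\equiv0$ and $|z|^2\equiv m$ modulo $v$, the limit equals $v$, by Hensel's lemma. In that case \eqref{e:beta} gives
\[
w_{m,v}(z)\geq v\,\eta_v(m),\qquad\eta_v(m):=1-v^{-3/2}-v^{-1}\one_{v\mid m}>0 .
\]
Note that $\eta_v(m)$ depends only on $m$ modulo $v$.

Each residue class modulo $W$ contains infinitely many of the $\lambda_k^2$, as one sees by applying the hypothesis to multiples of $W$. Given $x$, let $\lambda_k\to\infty$ in \eqref{e:limit} with $\lambda_k^2\equiv|x|^2\pmod W$. For $v\mid W$, the congruence $|x-y|^2\equiv\lambda_k^2\pmod v$ then says that the reduction of $x$ lies in
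\[
V_y=\{x\in\mathbb F_v^d:2x\cdot y=|y|^2\}.
\]
Averaging over $x$, and using the Chinese remainder theorem, we obtain
\[
\E_x\,A_\Lambda\phi(x)\geq\E_y\,\phi(y)\prod_{v\mid W}h_v(y),\qquad h_v(y)=v^{1-d}\sum_{x\in V_y\setminus\{y\}}\eta_v(|x|^2).
\]

The set $V_y$ is all of $\mathbb F_v^d$ if $y\equiv0\pmod v$, and is a hyperplane otherwise. So $|V_y|=v^{d-1}\gcd(y,v)$. A totally isotropic subspace of $\mathbb F_v^d$ has dimension at most $d/2<d-1$. Hence $|x|^2$ restricts to a nonzero quadratic polynomial on $V_y$, and vanishes on a proportion at most $2/v$ of it. It follows that
\[
h_v(y)\geq\gcd(y,v)\bigl(1-v^{-3/2}-2v^{-2}-v^{1-d}\bigr).
\]
The last factor is positive for every $v\geq3$, and its product over all odd primes converges to a positive number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Suppose that $\|A_\Lambda f\|_{p_\ast,\infty}\lesssim\|f\|_{p_\ast,t}$ on $\Z^d$. We may assume that $1<t<\infty$. The same inequality then holds for $W$-periodic functions $\phi$, with norms taken with respect to $\E$, uniformly in $W$. To see this, keep finitely many radii, apply the inequality to $\phi\one_{[0,JW)^d}$, let $J\to\infty$, and then let the set of radii increase to $\Lambda$.

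On a probability space, $L^{p_\ast,\infty}$ embeds in $L^1$. So Lemma~\ref{l:gcd} gives $\E\,\phi\gcd(\cdot,W)\lesssim\|\phi\|_{p_\ast,t}$ for all $W$-periodic $\phi\geq0$. Since $p_\ast'=d-1$, duality of Lorentz spaces yields
\begin{equation}\label{e:absurd}
\sup_W\,\|\gcd(\cdot,W)\|_{d-1,t'}<\infty .
\end{equation}
Let $W$ be the product of the odd primes up to $2X$. For each odd squarefree $g\leq2X$,
\[
\PP\bigl(\gcd(y,W)=g\bigr)=g^{-d}\prod_{v\mid W/g}(1-v^{-d})\geq\frac{g^{-d}}{\zeta(d)} .
\]
The odd squarefree integers have positive density. Summing over $u<g\leq2u$, we find that $\PP(\gcd(y,W)>u)\gtrsim u^{1-d}$ for $u_0\leq u\leq X$, where $u_0$ is an absolute constant. Therefore
\[
\|\gcd(\cdot,W)\|_{d-1,t'}^{t'}\simeq\int_0^\infty\Bigl[u\,\PP\bigl(\gcd(y,W)>u\bigr)^{\frac1{d-1}}\Bigr]^{t'}\frac{du}u\gtrsim\log\frac X{u_0},
\]
which contradicts \eqref{e:absurd} as $X\to\infty$.

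The case $t=p_\ast$ rules out weak type $(p_\ast,p_\ast)$. A weak type bound at some $p<p_\ast$ would interpolate with the $\ell^\infty$ bound to give strong type at $p_\ast$, so it is ruled out as well.
\end{proof}

This obstruction cannot be detected at any one prime. By the Chinese remainder theorem, there is a lacunary sequence with $\lambda_k^2\equiv1\pmod{2^k}$ such that, for every odd prime $v\leq k$, the integer $\lambda_k^2$ is congruent modulo $v^k$ to the least nonnegative residue of $k$ modulo $v$. Theorem~\ref{t:lower} applies to it. Yet for each prime $v$ it occupies only $O_v(j)$ classes modulo $v^j$. All of its $v$-adic Minkowski dimensions are therefore zero, and the conjecture of \cite{H2} would predict boundedness for every $p>1$.

\begin{thebibliography}{99}

\bibitem{AM} T.~C. Anderson and J. Madrid, \emph{New bounds for discrete lacunary spherical averages}, arXiv:2001.11557.

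\bibitem{BP} A. Benedek and R. Panzone, \emph{The spaces $L^p$, with mixed norm}, Duke Math. J. \textbf{28} (1961), 301--324.

\bibitem{B1} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

\bibitem{B2} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{69} (1989), 5--45.

\bibitem{C} B. Cook, \emph{A note on discrete spherical averages over sparse sequences}, arXiv:1808.03822.

\bibitem{CH} B. Cook and K. Hughes, \emph{Bounds for lacunary maximal functions given by Birch--Magyar averages}, arXiv:1905.09189.

\bibitem{H1} K. Hughes, \emph{The discrete spherical averages over a family of sparse sequences}, arXiv:1609.04313.

\bibitem{H2} K. Hughes, \emph{A conjecture for arithmetic spherical maximal functions}, arXiv:2605.22712.

\bibitem{I} A.~D. Ionescu, \emph{An endpoint estimate for the discrete spherical maximal function}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1411--1417.

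\bibitem{IW} A.~D. Ionescu and S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. \textbf{19} (2006), 357--383.

\bibitem{KLM} R. Kesler, M.~T. Lacey and D. Mena Arias, \emph{Lacunary discrete spherical maximal functions}, New York J. Math. \textbf{25} (2019), 541--557; arXiv:1810.12344.

\bibitem{LL} X. Lai and S. Liu, \emph{Endpoint weak-type bounds for the discrete spherical maximal function}, arXiv:2612.26937.

\bibitem{LLLS} S. Lee, J. Li, C.-W. Liang and C.-Y. Shen, \emph{On endpoint estimates for discrete spherical averages over sparse sequences}, arXiv:2608.03004.

\bibitem{M} A. Magyar, \emph{On the distribution of lattice points on spheres and level surfaces of polynomials}, J. Number Theory \textbf{122} (2007), 69--83.

\bibitem{MSW} A. Magyar, E.~M. Stein and S. Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. (2) \textbf{155} (2002), 189--208.

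\bibitem{S} E.~M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\end{thebibliography}

\end{document}
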